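# Boundedness of Bergman projectors on arbitrary tube and Siegel domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Omega\subseteq\mathbb R^m$ be any open convex set without affine lines. We prove that the Bergman projector of the tube $\mathbb R^m+i\Omega$ is bounded on $L^p$ whenever $\max(p,p')<3+4/(m-2)$. The same holds on every Siegel domain of type II over a cone in $\mathbb R^m$, and we also give a weighted version. No homogeneity, smoothness, or curvature is required.

The range cannot be enlarged. It is the exact range of boundedness on the tube over any cone with a bounded cross-section of class $C^2$. Previously, the range was known to be exact for Lorentz cones, which thus turn out to be the worst of all convex bases.

## 1. Introduction

We investigate the $L^p$ continuity of the Bergman projector on the domains
$$D=\{(\zeta,z)\in E\times\mathbb C^m:\ \operatorname{Im}z-\Phi(\zeta)\in\Omega\},$$
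where $\Omega\subseteq\mathbb R^m$ is open, convex, and free of affine lines, and $\Phi$ is a hermitian map. Precise definitions are given in Section 2. For $E=\{0\}$ these are the tubes with convex base. When $\Omega$ is a cone they are the Siegel domains of type II. No group is assumed to act transitively on $D$.

We first recall how the problem developed. On the upper half-plane, the Bergman projector is bounded on $L^p$ for every $p\in(1,\infty)$. Békollé and Bonami [BB] found that this fails on the tube over the Lorentz cone of $\mathbb R^m$, $m\geq3$, where
$$\max(p,p')<3+\frac4{m-2}\tag{1.1}$$
is necessary. By exploiting the cancellations of the kernel, sufficiency was proved in [BBPR] with $2$ in place of $4$. In [BBGR] the problem was reduced to inequalities for a Whitney decomposition of the dual cone. The decoupling theorem of Bourgain and Demeter [BD1] then showed that (1.1) is also sufficient; see [BN, BGN].

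Sufficient conditions are known for symmetric cones [BBGR], homogeneous cones [NT], and homogeneous Siegel domains of type II [N, BGN]. In this last setting, Calzi and Peloso [CP] proved that the continuity of Bergman projectors is equivalent to atomic decomposition, to duality, and to a description of the boundary values. All these works rely on a transitive group, which supplies explicit kernels, power functions for Schur's test, and rescalings. We know of no earlier estimate with $p\neq2$ that covers all convex cones.

We show that homogeneity is unnecessary, even for the sharp range. Our weights are the powers $V^\alpha$, $\alpha\geq0$, of
$$V(y):=|(\Omega-y)\cap(y-\Omega)|.$$
On symmetric cones these are the usual powers of the determinant. Let $P_\alpha$ be the corresponding projector, so that $P_0$ is the ordinary Bergman projector, and set
$$p_\alpha:=3+\frac{4+m\alpha}{m-2}\qquad(p_\alpha:=\infty\text{ if }m=2).$$
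Our main results are the following.

- **Theorem 4.1.** *For every $\Omega$ and $\Phi$, the projector $P_\alpha$ is bounded on $L^p_\alpha(D)$ if $\max(p,p')<p_\alpha$. The bound does not depend on $\Omega$ or $\Phi$.*
- **Theorem 5.1.** *On the tube over a cone whose cross-section has at least one point of positive curvature, this condition is also necessary.*

Thus $P_0$ is bounded for $3/2\leq p\leq3$ on every such domain in every dimension, and no larger interval has this property. For particular bases, such as the orthant, the range is larger than (1.1). We do not determine it for every base, and we do not treat mixed norms.

The proof has two main parts. The first is a decoupling inequality for the Macbeath regions of an arbitrary convex body, weighted by their volumes (Proposition 3.1). It uses the broad–narrow method of Bourgain and Guth [BG], multilinear Kakeya [BCT, G], and the ball inflation of [BD1, BD2]. Without curvature, ball inflation may stall. We therefore let the body choose the scales, and we show that whenever the scales grow slowly there are correspondingly few regions. For planar curves, Roy [R] proved a uniform $\ell^2$ decoupling theorem by a different method; we do not use it.

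The second part replaces the triangular group of a homogeneous cone. We decouple one coordinate at a time along a fixed flag, in the spirit of Knothe's rearrangement [K]. The resulting weights can be integrated over $\Omega$ without loss (Proposition 3.5 and Lemma 4.3).

The general scheme of frequency decomposition comes from [BBGR], and the passage to cones comes from Pramanik and Seeger [PS]. Littlewood–Paley decompositions by Macbeath regions were developed by Bampouras and Perfekt [BP1, BP2] for Hankel operators and Fourier inequalities.

Section 2 collects the convex geometry we need. Section 3 contains the decoupling inequalities, Section 4 the continuity of $P_\alpha$, and Section 5 the sharpness of the range. The proof of Proposition 3.1 occupies Section 6.

## 2. Preliminaries

The *spectrum* of a function is the support of its Fourier transform. Implicit constants may depend on dimensions, exponents, and the parameter $A$ below, but never on the convex sets involved.

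### 2.1. Siegel Domains

Fix $m\geq2$, a non-empty open convex set $\Omega\subseteq\mathbb R^m$ without affine lines, and a finite-dimensional complex Hilbert space $E$, possibly zero. Let $\Phi:E\times E\to\mathbb C^m$ be hermitian. We assume that $\Phi(\zeta):=\Phi(\zeta,\zeta)$ is a non-zero recession direction of $\Omega$ for $\zeta\neq0$, that is, $\Phi(\zeta)\neq0$ and $\Omega+\mathbb R_+\Phi(\zeta)\subseteq\Omega$.

We use on $D$ the coordinates $(\zeta,x,y)\in E\times\mathbb R^m\times\Omega$, where $z=x+i\Phi(\zeta)+iy$. Put $L^p_\alpha(D):=L^p(V(y)^\alpha\,d\zeta\,dx\,dy)$. Let $P_\alpha$ be the orthogonal projector of $L^2_\alpha(D)$ onto its holomorphic subspace.

### 2.2. Macbeath Regions

A *body* is a non-empty bounded open convex set $K\subseteq\mathbb R^d$. It is *normalized* if $B(0,1)\subseteq K\subseteq B(0,d)$. By John's theorem, this can be arranged by an affine map. For $x,x'\in K$ define
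$$M_K(x):=\{u:x\pm u\in\overline K\},\qquad \delta_K(x,x'):=\sup_\ell\Big|\log\frac{\ell(x)}{\ell(x')}\Big|,$$
where $\ell$ runs through the affine functions that are positive on $K$. The closed balls $B_K(x,A)$ of $\delta_K$ are convex. Since $u\in M_K(x)$ exactly when $|\ell(x+u)-\ell(x)|\leq\ell(x)$ for every such $\ell$, the following hold.

**(M1)** We have $x+(1-e^{-A})M_K(x)\subseteq B_K(x,A)\subseteq x+e^AM_K(x)$, and $M_K(x')\subseteq e^AM_K(x)$ for $x'\in B_K(x,A)$. By comparison of volumes, a ball of radius $A$ contains $O_{A,\varepsilon}(1)$ points of an $\varepsilon$-separated set.

**(M2)** An affine map $\pi$ with $\pi K\subseteq K'$ does not increase distances, and it maps $x+M_K(x)$ into $\pi x+M_{K'}(\pi x)$.

**(M3)** If $l$ is positive and concave on $K$, then $l(x')\leq e^{\delta_K(x,x')}l(x)$.

For normalized $K$ and $R\geq2$, put $K_R:=(1+1/R)K$, and write $M_R,\delta_R,B_R$ for the objects attached to $K_R$. Let $\|\cdot\|_K$ be the gauge of $K$, and put $\xi^\flat:=\xi/\|\xi\|_K\in\partial K$. For $y\in\partial K$, fix $\ell_y$ in the polar body $K^\circ$ with $\ell_y(y)=1$. The positive affine functions on $K_R$ are the positive multiples of $1+1/R-\ell$, $\ell\in K^\circ$. This gives the following facts.

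**(N1)** If $x\in\overline K$ and $R\leq R'$, then $B(0,1/R)\subseteq M_R(x)$ and $M_{R'}(x)\subseteq M_R(x)\subseteq(R'/R)M_{R'}(x)$.

**(N2)** If $y\in\partial K$, then $|\ell_y(u)|\leq1/R$ for $u\in M_R(y)$. Hence $R^{-d}\lesssim|M_R(y)|\lesssim R^{-1}$, and $B_R(y,A)$ lies in the slab $|\ell_y(\xi)-1|\leq e^A/R$.

**(N3)** Let $R\geq2e^A$. Suppose that $\xi\in B_R(y,A)$ for some $y\in\partial K$, or that $1-1/R\leq\|\xi\|_K\leq1$. Then $|\xi-\xi^\flat|\lesssim1/R$ and $\delta_R(\xi,\xi^\flat)\lesssim1$. Indeed, the values of $1+1/R-\ell$ at $\xi$ and $\xi^\flat$ are both $\gtrsim1/R$ and differ by $O(1/R)$.

For a symmetric compact convex set $M$, let $a_i(M)$ be the largest radius of a centred $i$-dimensional Euclidean ball contained in $M$. The numbers $a_1\geq\dots\geq a_d$ are comparable to the semi-axes of the John ellipsoid of $M$. Note that $a_d(M_K(x))=\operatorname{dist}(x,\partial K)$.

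The next lemma refines the classical count of Macbeath regions (cf. [BL]) by the term containing $a_n$.

**Lemma 2.1.** *Let $d=n+1\geq2$, $B(0,1)\subseteq K\subseteq B(0,2d)$, and $0<h\leq1$. Take $x_1,\dots,x_N\in K$ with $h/A\leq\operatorname{dist}(x_k,\partial K)\leq Ah$, at most $A$ of which lie in any $\delta_K$-ball of radius $1$. Then*
$$N\lesssim h^{-n/2},\qquad\sum_k|M_K(x_k)|\big(h^{-1}+a_n(M_K(x_k))^{-2}\big)\lesssim1.$$

*Proof.* Let $H_x$ be the support function of $K-x$, and put $b(x):=\log\int e^{-H_x(\eta)}\,d\eta$. Then $\nabla b(x)$ and $\nabla^2b(x)$ are the mean and covariance of the probability density proportional to $e^{-H_x}$.

The mean of $H_x$ for this density is $d$, and $H_x(\eta)\geq\operatorname{dist}(x,\partial K)|\eta|$. Hence $|\nabla b(x)|\leq d/\operatorname{dist}(x,\partial K)$. On the polar body $Q=\{H_x\leq1\}$, which contains $0$, the density is $\gtrsim1/|Q|$. So the variance of $u\cdot\eta$ is $\gtrsim\sup_{\eta\in Q}|u\cdot\eta|^2$, which is the squared gauge of $u$ with respect to $M_K(x)$. Therefore
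$$\det(I+h\nabla^2b(x))\gtrsim\prod_{i=1}^d\big(1+h\,a_i(M_K(x))^{-2}\big).$$

The map $x\mapsto x+h\nabla b(x)$ is injective, since $b$ is convex. It is uniformly bounded on the union of the sets $x_k+\frac12M_K(x_k)$, and these have bounded overlap. Integrating its Jacobian, with $a_{i,k}:=a_i(M_K(x_k))$, we obtain
$$\sum_k\prod_{i=1}^d\big(a_{i,k}+h/a_{i,k}\big)\lesssim1.$$
The last factor is $\gtrsim1$ and the others are at least $h^{1/2}$, which gives the first estimate. The product is also $\gtrsim|M_K(x_k)|\,h^{-1}(1+h/a_{n,k}^2)$, which gives the second. ∎

### 2.3. Systems

**Definition 2.2.** An *$A$-system* in a body $K$ is a finite family $(x_k,f_k)$ such that:

- $x_k\in K$, and each ball of radius $1$ contains at most $A$ of the $x_k$;
- $f_k\in L^p(\mathbb R^d)$ has spectrum in $U_k:=B_K(x_k,A)$.

The system is *standard* if the $x_k$ are $1$-separated and one may take $U_k:=x_k+\frac12M_K(x_k)$. *Conical* systems are defined in the same way, except that $f_k\in L^p(\mathbb R^{d+1})$ has spectrum in $\{t(\xi,1):\xi\in U_k,\ r/2\leq t\leq3r\}$, for some $r>0$ independent of $k$.

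Let $\mathrm{vol}$ be the volume of the convex hull of the sets $x_k+M_K(x_k)$, so that $\mathrm{vol}\leq|K|$. We call $(p,\gamma)$ *admissible in dimension $d$* if, for every $A$, all $A$-systems in all bodies of $\mathbb R^d$ satisfy
$$\Big\|\sum_kf_k\Big\|_p^p\lesssim\sum_k\Big(\frac{\mathrm{vol}}{|M_K(x_k)|}\Big)^\gamma\|f_k\|_p^p.\tag{2.1}$$

Admissibility persists when $\gamma$ increases. For a set $\tau$ of indices, we write $f_\tau:=\sum_{k\in\tau}f_k$.

**Remark 2.3.** (a) Take a subfamily of a standard system, and let $K'$ be the interior of the convex hull of its sets $x_k+M_K(x_k)$. By (M2), the subfamily is standard in $K'$, and $M_{K'}(x_k)=M_K(x_k)$.

(b) To prove (2.1), it suffices to treat standard systems in normalized bodies, with $|K|$ in place of $\mathrm{vol}$. Indeed, cover $B_K(x_k,A)$ by $O(1)$ sets $z+\frac14M_K(z)$, and split $f_k$ by a partition of unity subordinate to the sets $z+\frac12M_K(z)$. After normalizing $M_K(x_k)$, one sees that the multipliers have kernels bounded in $L^1$. The pieces can be sorted into $O(1)$ standard systems, and volumes change by bounded factors by (M1). Then apply (a).

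The same reduction works for conical systems, because affine maps of $\mathbb R^d$ lift to linear maps of $\mathbb R^{d+1}$ that preserve $t$.

(c) In a standard system in a normalized body, call $k$ *$R$-close* if $\|x_k\|_K\geq1-1/R$. All but $O_R(1)$ indices are $R$-close. For these indices and large $R$, (N3) and (M2) give
$$x_k+\tfrac12M_K(x_k)\subseteq B_R(x_k^\flat,C),\qquad x_k+M_K(x_k)\subseteq x_k^\flat+CM_R(x_k^\flat).$$

**Lemma 2.4.** *Let $U_\tau$ be finitely many bounded convex sets with non-empty interior. Assume that the sets $U_\tau+A^{-1}(U_\tau-U_\tau)$ have overlap at most $A$. If $f_\tau$ has spectrum in $U_\tau$, $\beta_\tau>0$, and $2\leq s<\infty$, then*
$$\Big\|\sum f_\tau\Big\|_s^s\lesssim\Big(\sum\beta_\tau\Big)^{s-2}\sum\beta_\tau^{2-s}\|f_\tau\|_s^s.\tag{2.2}$$

*Proof.* Choose $\chi_\tau$ equal to $1$ on $U_\tau$ and supported in the enlarged set, with $\|\check\chi_\tau\|_1\lesssim1$. The map $(h_\tau)\mapsto\sum\beta_\tau\check\chi_\tau*h_\tau$ is bounded into $L^2$ for the norm $(\sum\beta_\tau^2\|h_\tau\|_2^2)^{1/2}$. It maps $\ell^\infty(L^\infty)$ into $L^\infty$ with norm $\lesssim\sum\beta_\tau$. Interpolate, and take $h_\tau=f_\tau/\beta_\tau$. ∎

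### 2.4. Lattices

For $\lambda\in\mathbb R^m$ and $y\in\Omega$, put
$$g(\lambda,y):=\sup_{y'\in\Omega}\lambda\cdot(y-y')\in[0,\infty].$$
This function is convex, positively homogeneous, and lower semicontinuous in $\lambda$. Let $\Lambda$ be the interior of the set of $\lambda$ for which it is finite. For $\lambda\in\Lambda$, the caps $\Omega(\lambda,L):=\{y\in\Omega:g(\lambda,y)<L\}$ are bounded, and $\lambda$ attains its minimum over $\overline\Omega$ at some point $y_\lambda$. Define the norm
$$|\xi|_\lambda:=\sup\{\xi\cdot(y-y'):y,y'\in\Omega(\lambda,1)\}.$$

For $L\geq1$, the homothety with centre $y_\lambda$ and ratio $1/L$ maps $\Omega(\lambda,L)$ into $\Omega(\lambda,1)$. Hence
$$|\xi\cdot(y-y_\lambda)|\leq|\xi|_\lambda(1+g(\lambda,y)),\qquad|\Omega(\lambda,L)|\leq L^m|\Omega(\lambda,1)|.\tag{2.3}$$
It follows that, if $|\xi|_\lambda\leq1/2$, then $\lambda+\xi\in\Lambda$ and
$$\frac12\leq\frac{1+g(\lambda+\xi,y)}{1+g(\lambda,y)}\leq2.\tag{2.4}$$
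In particular, $|\cdot|_{\lambda+\xi}\approx|\cdot|_\lambda$. For every recession direction $v\neq0$ of $\Omega$ we have $\lambda\cdot v>0$, and considering the ray $y_\lambda+\mathbb R_+v$ gives
$$|\xi\cdot v|\leq|\xi|_\lambda\,\lambda\cdot v.\tag{2.5}$$
Also, $|\lambda|_\lambda\leq1$.

If $y\in\Omega(\lambda,L)$ and $y\pm u\in\Omega$, then $y\pm u\in\Omega(\lambda,2L)$. Thus
$$V(y)=|M_{\Omega(\lambda,2L)}(y)|\qquad\text{for }y\in\Omega(\lambda,L).\tag{2.6}$$
Moreover, $V\gtrsim|\Omega(\lambda,1)|$ on the concentric half of the John ellipsoid of $\Omega(\lambda,1)$. Together with (2.3), this gives, for $c>0$,
$$\int_\Omega e^{-cg(\lambda,y)}V(y)^\alpha\,dy\approx_c|\Omega(\lambda,1)|^{1+\alpha}.\tag{2.7}$$

Put $\varepsilon_0:=1/(8m^2)$. The norms $|\cdot|_\lambda$ are slowly varying, so the usual covering argument [H, §1.4] gives points $\lambda_k\in\Lambda$ and smooth real functions $\psi_k,\tilde\psi_k$ with the following properties, where $\Theta_k$ is the unit ball of $|\cdot|_{\lambda_k}$:

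- the sets $\lambda_k+\varepsilon_0\Theta_k$ have bounded overlap and contain the supports of $\psi_k$ and $\tilde\psi_k$;
- $\sum\psi_k=1$ on $\Lambda$, and $\tilde\psi_k\psi_k=\psi_k$;
- all derivatives of $\psi_k$ and $\tilde\psi_k$, measured by $|\cdot|_{\lambda_k}$, are bounded uniformly in $k$.

We write $y_k:=y_{\lambda_k}$, $\Omega_k:=\Omega(\lambda_k,1)$, and $\mu_k:=|\Omega_k|^{1+\alpha}$. By John's theorem, $|\Theta_k|\approx|\Omega_k|^{-1}$.

## 3. Decoupling

The following inequality is the analytic core of the paper. Its proof is deferred to Section 6.

**Proposition 3.1.** *Let $d=n+1\geq2$ and $\gamma>1$. Then $(3+4/n,\gamma)$ is admissible in dimension $d$.*

**Lemma 3.2.** *In dimension $1$, every $(p,\gamma)$ with $2\leq p<\infty$ and $\gamma>0$ is admissible. If Proposition 3.1 holds in dimension $d=n+1$, and $p_*:=3+4/n$, then $(p,\gamma)$ is admissible in that dimension whenever*
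$$2\leq p\leq p_*,\ \ \gamma>\frac{p-2}{p_*-2},\qquad\text{or}\qquad p_*\leq p<\infty,\ \ \gamma>1+\frac{n(p-p_*)}{n+2}.$$

*Proof.* Take a standard system in a normalized body, and put $\theta_k:=|M_K(x_k)|/|K|$. If $d=1$, each dyadic range of $\theta_k$ contains $O(1)$ indices, and Hölder's inequality suffices.

Let $d\geq2$ and $n/(n+2)<\beta\leq1$. By Lemma 2.1 and Hölder's inequality, the sum of $\theta_k^\beta$ over the points at distance $\approx h$ from $\partial K$ is $\lesssim h^{\beta-n(1-\beta)/2}$. Hence $\sum\theta_k^\beta\lesssim1$.

Choose $\chi_k$ equal to $1$ on $x_k+\frac12M_K(x_k)$ and supported in $x_k+\frac34M_K(x_k)$, with $\|\check\chi_k\|_1\lesssim1$. For $Th:=\sum\check\chi_k*h_k$ and $\varepsilon>0$, we have
$$\|Th\|_2^2\lesssim\sum\|h_k\|_2^2,\qquad\|Th\|_{p_*}^{p_*}\lesssim\sum\theta_k^{-1-\varepsilon}\|h_k\|_{p_*}^{p_*},\qquad\|Th\|_\infty\lesssim\sup_k\theta_k^{-\beta}\|h_k\|_\infty.$$
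Interpolation with change of weights gives the result. ∎

**Proposition 3.3.** *If $(p,\gamma_1)$ is admissible in dimension $d$ and $\gamma>\gamma_1$, then conical systems satisfy (2.1) with exponent $\gamma$.*

*Proof.* We may assume that the system is standard and that $r=1$. Fix a large $R$. A partition of unity in $t$ and a dilation reduce us, at a cost depending only on $R$, to spectra on which $1\leq t\leq1+1/(2dR)$. Let $\mathcal D<\infty$ be the best constant in (2.1), with $|K|$ in place of $\mathrm{vol}$, for such systems with at most $J$ elements.

Normalize $K$. Group the $R$-close indices according to the point $y_\tau$ nearest to $x_k^\flat$ in a maximal $1$-separated subset of $(\partial K,\delta_R)$. On the spectra, $|t\xi-\xi|\leq1/(2R)$. So, by (N1) and Remark 2.3(c), $(y_\tau,f_\tau)$ is a $C$-system in $K_R$ once the last variable is frozen. By Fubini's theorem and Remark 2.3(a),
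$$\Big\|\sum f_\tau\Big\|_p^p\lesssim\sum_\tau|M_R(y_\tau)|^{-\gamma_1}\|f_\tau\|_p^p\lesssim\mathcal D\sum_\tau|M_R(y_\tau)|^{\gamma-\gamma_1}\sum_{k\in\tau}|M_K(x_k)|^{-\gamma}\|f_k\|_p^p.$$
There are $O_R(1)$ other indices. Hence $\mathcal D\leq C_R+CR^{\gamma_1-\gamma}\mathcal D$ by (N2). For large $R$, this bounds $\mathcal D$ independently of $J$. ∎

**Corollary 3.4.** *If $2\leq p<p_\alpha$, there is $\gamma\in(0,1+\alpha)$ such that (2.1) holds for conical systems in every dimension $d\leq m-1$.*

*Proof.* For $d\geq2$, the threshold for $\gamma$ in Lemma 3.2 is below $1+\alpha$ when $p<3+(4+(d+1)\alpha)/(d-1)$. This bound decreases with $d$ and equals $p_\alpha$ for $d=m-1$. Apply Propositions 3.1 and 3.3. ∎

We now improve the factor $\mathrm{vol}$ by using a flag. For $x\in K\subseteq\mathbb R^d$, let $l_j(x)$ be the length of the interval
$$\{\xi_j:\ \xi\in K,\ \xi_i=x_i\text{ for all }i>j\}.$$
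It is a positive concave function of $x$ that depends only on $x_{j+1},\dots,x_d$.

**Proposition 3.5.** *Take $p,\gamma$ as in Corollary 3.4, and $d\leq m-1$. Every conical $A$-system in $K\subseteq\mathbb R^d$ satisfies*
$$\Big\|\sum_kf_k\Big\|_p^p\lesssim\sum_k\Big(\frac{l_1(x_k)\cdots l_d(x_k)}{|M_K(x_k)|}\Big)^\gamma\|f_k\|_p^p.$$

*Proof.* We use induction on $d$. For $d=1$ we have $l_1=|K|$, and the assertion is Corollary 3.4.

Let $\pi$ forget the first coordinate. Group the indices according to the point $z_\tau$ nearest to $\pi x_k$ in a maximal $1$-separated subset of $\pi K$. By (M2), freezing the first variable makes $(z_\tau,f_\tau)$ a conical $(A+1)$-system in $\pi K$. The lengths attached to $\pi K$ are $l_2,\dots,l_d$, so
$$\Big\|\sum f_\tau\Big\|_p^p\lesssim\sum_\tau\Big(\frac{l_2\cdots l_d(z_\tau)}{|M_{\pi K}(z_\tau)|}\Big)^\gamma\|f_\tau\|_p^p.$$
For $k\in\tau$, the set $x_k+M_K(x_k)$ projects into $z_\tau+CM_{\pi K}(z_\tau)$. On the part of this set lying in $\pi K$, concavity gives $l_1\leq(1+C)\,l_1(z_\tau)$. So the subfamily $\tau$ has $\mathrm{vol}\lesssim l_1(z_\tau)|M_{\pi K}(z_\tau)|$. Apply Corollary 3.4 to each $f_\tau$, and use (M3) to replace $z_\tau$ by $\pi x_k$. ∎

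## 4. Continuity of $P_\alpha$

**Theorem 4.1.** *Take $\alpha\geq0$ and $p\in(1,\infty)$ with $\max(p,p')<p_\alpha$. Then $P_\alpha$ induces an endomorphism of $L^p_\alpha(D)$, whose norm is bounded in terms of $m$, $\dim E$, $\alpha$, and $p$ only.*

The theorem will follow from an estimate for extension operators. For a function $f$ on $\mathbb R^m$, define $S_kf$ on $\mathbb R^m\times\Omega$ by
$$\widehat{S_kf}(\lambda,y):=\tilde\psi_k(\lambda)e^{-\lambda\cdot(y-y_k)}\hat f(\lambda).$$
By (2.3), every derivative of this multiplier, measured by $|\cdot|_{\lambda_k}$, is $O(e^{-g(\lambda_k,y)/4})$. Hence, for all $p\geq1$,
$$\|S_kf(\cdot,y)\|_p\lesssim e^{-g(\lambda_k,y)/4}\|f\|_p.\tag{4.1}$$

**Proposition 4.2.** *If $1\leq p<p_\alpha$, then every finite family $(f_k)$ satisfies*
$$\int_\Omega\Big\|\sum_kS_kf_k(\cdot,y)\Big\|_p^pV(y)^\alpha\,dy\lesssim\sum_k\mu_k\|f_k\|_p^p.$$

We first prove a lemma. For a body $U\subseteq\mathbb R^m$ and $y\in U$, let $\rho_j(y)$ be the distance from $y_j$ to the complement of the interval
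$$\{y'_j:\ y'\in U,\ y'_i=y_i\text{ for all }i<j\}.$$
Here the coordinates are frozen in the order opposite to that used for the $l_j$.

**Lemma 4.3.** *If $\alpha\geq0$ and $\gamma<1+\alpha$, then*
$$\int_U(\rho_1\cdots\rho_m)^{-\gamma}|M_U(y)|^\alpha\,dy\lesssim|U|^{1+\alpha-\gamma}.$$

*Proof.* Let $\pi_j$ be the projection onto the first $j$ coordinates. The longest chord of the symmetric set $\pi_jM_U(y)$ in the $j$-th direction is the central one, and its length is at most $2\rho_j(y)$. So $|M_U(y)|\leq2^m\prod\rho_j(y)$.

Let $b_j$ be the maximal length of a chord of $\pi_jU$ in the $j$-th direction. Chord length is concave, so $|\pi_jU|\geq b_j|\pi_{j-1}U|/j$, and hence $\prod b_j\leq m!\,|U|$. The function $\rho_j$ depends only on $y_1,\dots,y_j$, and $\int\rho_j^{\alpha-\gamma}\,dy_j\lesssim b_j^{1+\alpha-\gamma}$. Integrate in $y_m,\dots,y_1$, in this order. ∎

*Proof of Proposition 4.2.* The case $p=1$ follows from (4.1) and (2.7). By interpolation we may assume that $p\geq2$. Take $\gamma$ as in Corollary 3.4.

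**Step I.** We reduce to the case in which, after an affine change of the variable $y$,
$$t_k:=(\lambda_k)_m>0,\qquad|\xi_m|\leq2m^2t_k\quad\text{for all }\xi\in\Theta_k.\tag{4.2}$$
If $\Omega$ is unbounded, take a recession direction as the last basis vector and use (2.5).

If $\Omega$ is bounded, normalize it. Then $\Omega(\lambda,1)$ contains a ball of radius $(1+2m|\lambda|)^{-1}$, so $\Theta_k\subseteq B(0,2m|\lambda_k|)$ when $|\lambda_k|\geq1$. These indices split into $2m$ classes according to the position and sign of the largest coordinate of $\lambda_k$. Each class satisfies (4.2) after a permutation and a change of sign. There are $O(1)$ indices with $|\lambda_k|<1$, because $\Theta_k\supseteq B(0,1/(2m))$. They are handled by (4.1) and (2.7).

**Step II.** Fix $y\in\Omega$, and powers of two $L\geq2$ and $r>0$. Let $\mathcal K(L,r)$ be the set of $k$ with
$$L/2\leq1+g(\lambda_k,y)<L,\qquad r\leq t_k<2r.$$
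Write $\lambda_k=t_k(x_k,1)$. Let $K$ be the interior of the bounded convex set
$$\{\xi\in\mathbb R^{m-1}:g(r(\xi,1),y)\leq4L\}.$$

By (2.4) and (4.2), for $k\in\mathcal K(L,r)$ the set $\lambda_k+2\varepsilon_0\Theta_k$ lies in the cone over $\overline K$. A linear form that is non-negative on this cone therefore changes by a factor in $[\frac12,\frac32]$ between $\lambda_k$ and any point of $\lambda_k+\varepsilon_0\Theta_k$. Thus
$$\lambda_k+\varepsilon_0\Theta_k\subseteq\{t(\xi,1):\ \xi\in B_K(x_k,\log3),\ r/2\leq t\leq3r\}.\tag{4.3}$$
In particular, $|\Theta_k|\lesssim r^m|M_K(x_k)|$.

Conversely, take $u\in M_K(x_k)$. Then $g(\lambda_k\pm t_k(u,0),y)\leq8L$. For $y'\in\Omega_k$ we have $\lambda_k\cdot(y'-y)\leq1$, and so $|t_k(u,0)\cdot(y'-y)|\leq8L+1$. Hence $CL\Theta_k$ contains $t_kM_K(x_k)\times\{0\}$. It also contains $\pm\lambda_k$, so $r^m|M_K(x_k)|\lesssim L^m|\Theta_k|$.

By (4.3), bounded overlap, and comparison of volumes, a $\delta_K$-ball of radius $1$ contains $O(L^m)$ of the $x_k$. So the pairs $(x_k,S_kf_k(\cdot,y))$, $k\in\mathcal K(L,r)$, form $O(L^m)$ conical $2$-systems in $K$.

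**Step III.** Let $\rho_j^{k,L}$ be the functions of Lemma 4.3 for $U=\Omega(\lambda_k,2L)$. We claim that
$$l_j(x_k)\leq\frac{12L}{r\,\rho_j^{k,L}(y)}\qquad(1\leq j\leq m-1).\tag{4.4}$$
Take $\xi\in K$ agreeing with $x_k$ in the coordinates $i>j$, and $y'\in U$ agreeing with $y$ in the coordinates $i<j$. Then
$$r(\xi-x_k)_j\,(y'-y)_j=r(\xi,1)\cdot(y'-y)-r(x_k,1)\cdot(y'-y)\geq-4L-2L.$$
The number $(y'-y)_j$ may be chosen freely in $(-\rho_j^{k,L}(y),\rho_j^{k,L}(y))$, and (4.4) follows.

Put $F_{L,r}:=\sum_{k\in\mathcal K(L,r)}S_kf_k(\cdot,y)$. Proposition 3.5, (4.1), and (4.4) give
$$\|F_{L,r}\|_p^p\lesssim L^Ce^{-L/8}\sum_{k\in\mathcal K(L,r)}\Big(\frac{r}{|\Theta_k|\prod_{j<m}\rho_j^{k,L}(y)}\Big)^\gamma\|f_k\|_p^p.$$

**Step IV.** Let $\kappa:=\sup\{t:y-(0,\dots,0,t)\in\Omega\}$. If $k\in\mathcal K(L,r)$, then $\rho_m^{k,L}(y)\leq\kappa$ and $r\kappa\leq g(\lambda_k,y)<L$. So only the values $r<L/\kappa$ occur, and Hölder's inequality gives
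$$\Big\|\sum_{L,r}F_{L,r}\Big\|_p^p\lesssim\sum_{L,r}L\Big(\frac L{r\kappa}\Big)^\gamma\|F_{L,r}\|_p^p\lesssim\sum_LL^Ce^{-L/8}\sum_{k:\,y\in\Omega(\lambda_k,L)}\Big(|\Theta_k|\prod_{j\leq m}\rho_j^{k,L}(y)\Big)^{-\gamma}\|f_k\|_p^p.$$
Multiply by $V(y)^\alpha$ and integrate over $\Omega$. By (2.6), Lemma 4.3, and (2.3), the coefficient of $\|f_k\|_p^p$ is at most a constant times
$$\sum_LL^Ce^{-L/8}|\Theta_k|^{-\gamma}|\Omega_k|^{1+\alpha-\gamma}\lesssim\mu_k.\qquad∎$$

*Proof of Theorem 4.1.* Take the Fourier transform in $x$. By the Cauchy–Riemann equations, $F\in L^2_\alpha(D)$ is holomorphic if and only if, for almost every $\lambda$, the function $e^{\lambda\cdot(y+\Phi(\zeta))}\hat F(\zeta,\lambda,y)$ is independent of $y$ and entire in $\zeta$.

The function $e^{-\lambda\cdot y}$ belongs to $L^2(\Omega,V^\alpha)$ for $\lambda\in\Lambda$, by (2.7). It does not for $\lambda\notin\overline\Lambda$, since then $\lambda\cdot v<0$ for some recession direction $v$, and $V$ is non-decreasing along $v$.

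So $P_\alpha$ vanishes on the frequencies outside $\Lambda$. At $\lambda\in\Lambda$, it is the tensor product of the projector onto $\mathbb Ce^{-\lambda\cdot y}$ and the Fock projector $\Pi_\lambda$ of $L^2(E)$. The kernel of $\Pi_\lambda$ is
$$c\,\det(\lambda\cdot\Phi)\,e^{-\lambda\cdot\Phi(\zeta-\zeta')+2i\lambda\cdot\operatorname{Im}\Phi(\zeta,\zeta')}.$$

Let $S_k$ act with $\zeta$ as a parameter, and put $I_k(\lambda):=\int_\Omega e^{-2\lambda\cdot(y-y_k)}V(y)^\alpha\,dy$. Then, weakly on $L^2_\alpha(D)$,
$$P_\alpha=\sum_kS_kT_kS_k^*,$$
where $T_k$ is the operator on $L^2(E\times\mathbb R^m)$ with symbol $\psi_k(\lambda)I_k(\lambda)^{-1}\Pi_\lambda$.

We estimate $T_k$, measuring derivatives by $|\cdot|_{\lambda_k}$ on the support of $\psi_k$. By (2.3) and (2.7), $I_k\approx\mu_k$ and all derivatives of $I_k$ are $O(\mu_k)$. By (2.5), $|\xi\cdot\Phi(\zeta)|\leq|\xi|_{\lambda_k}\lambda_k\cdot\Phi(\zeta)$. So all derivatives of $\psi_k(\lambda)I_k(\lambda)^{-1}\det(\lambda\cdot\Phi)e^{-\lambda\cdot\Phi(\zeta)}$ are bounded by constant multiples of
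$$\mu_k^{-1}\det(\lambda_k\cdot\Phi)\,e^{-\lambda_k\cdot\Phi(\zeta)/4}.$$
The same quantity therefore bounds the $L^1(\mathbb R^m)$ norm of the inverse Fourier transform. The remaining factor in the kernel of $\Pi_\lambda$ only translates the variable $x$. Integrating in $\zeta$ and using Schur's test, we get $\|T_k\|_{L^p\to L^p}\lesssim\mu_k^{-1}$.

Integrate Proposition 4.2 over $E$, for the exponents $p'$ and $p$, and dualize. For $F,F'\in C_c(D)$ this gives
$$\sum_k\mu_k^{1-p}\|S_k^*F\|_p^p\lesssim\|F\|_{L^p_\alpha}^p,\qquad\sum_k\mu_k^{1-p'}\|S_k^*F'\|_{p'}^{p'}\lesssim\|F'\|_{L^{p'}_\alpha}^{p'}.$$
By Hölder's inequality,
$$|\langle P_\alpha F,F'\rangle|\lesssim\sum_k\mu_k^{-1}\|S_k^*F\|_p\|S_k^*F'\|_{p'}\lesssim\|F\|_{L^p_\alpha}\|F'\|_{L^{p'}_\alpha}.\qquad∎$$

## 5. Sharpness

We say that a body has a *point of positive curvature* if, near some boundary point and in suitable affine coordinates $(u,s)$, it is given by $s>\phi(u)$ with $\phi(u)=|u|^2+o(|u|^2)$. Every body of class $C^2$ has one: take a boundary point farthest from the origin.

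**Theorem 5.1.** *Let $m\geq3$, $\alpha\geq0$, and $1<p<\infty$. Let $\Omega\subseteq\mathbb R^m$ be a cone over a body that has a point of positive curvature, and let $D=\mathbb R^m+i\Omega$. Then $P_\alpha$ induces an endomorphism of $L^p_\alpha(D)$ if and only if $\max(p,p')<p_\alpha$.*

*Proof.* Sufficiency is Theorem 4.1.

For necessity, consider first the Lorentz cone $\Omega^0=\{(u,s,t):t>0,\ st>|u|^2\}$, with $\Delta=st-|u|^2$. By invariance, $V=c\Delta^{m/2}$. So our measure is $\Delta^{\nu-m/2}\,dx\,dy$ with $\nu=m(1+\alpha)/2$. The projector for this measure is unbounded when
$$\max(p,p')\geq\frac{\nu+m-1}{m/2-1}=p_\alpha,$$
because its kernel then fails to belong to $L^{\min(p,p')}_\alpha$; see [BBGRS, §1 and §2.2].

In general, choose coordinates $(u,s,t)$ in which $\Omega\cap\{t=1\}$ is as in the definition above, with the distinguished point at $u=0$, $s=0$. Let $\Omega^\varepsilon$ be the image of $\Omega$ under $(u,s,t)\mapsto(u/\varepsilon,s/\varepsilon^2,t)$. The norm of the projector is the same for $\Omega^\varepsilon$ and $\Omega$.

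By convexity, all the $\Omega^\varepsilon$ lie in a fixed cone $\{t>0,\ st\geq c|u|^2\}$. Their sections by $\{s+t=1\}$ converge to that of $\Omega^0$ as $\varepsilon\to0$. Hence $V_\varepsilon\to V_0$ locally uniformly on $\Omega^0$, and $V_\varepsilon(y)\lesssim|y|^m$.

Put $I_\varepsilon(\lambda):=\int_{\Omega^\varepsilon}e^{-2\lambda\cdot y}V_\varepsilon^\alpha\,dy\in(0,\infty]$. Then $I_\varepsilon\to I_0$ almost everywhere. This follows from dominated convergence inside the dual cone of $\Omega^0$, and from Fatou's lemma outside its closure.

For $F,F'\in C_c(\mathbb R^m+i\Omega^0)$ and small $\varepsilon\geq0$, the projector $P_\alpha^\varepsilon$ attached to $\Omega^\varepsilon$ satisfies
$$\langle P_\alpha^\varepsilon F,F'\rangle=c\int\frac{\mathcal L_\varepsilon F(\lambda)\,\overline{\mathcal L_\varepsilon F'(\lambda)}}{I_\varepsilon(\lambda)}\,d\lambda,\qquad\mathcal L_\varepsilon F(\lambda):=\int\hat F(\lambda,y)e^{-\lambda\cdot y}V_\varepsilon(y)^\alpha\,dy.$$
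By the Cauchy–Schwarz inequality, the integrand is dominated by a multiple of the integrable function $\|\hat F(\lambda,\cdot)\|_2\|\hat F'(\lambda,\cdot)\|_2$. So we may let $\varepsilon\to0$. An $L^p$ bound for $\Omega$ therefore gives one for $\Omega^0$, and this forces $\max(p,p')<p_\alpha$. ∎

## 6. Proof of Proposition 3.1

Throughout this section, $d=n+1\geq2$ and $p=3+4/n$.

For a cube $Q$ with side $R$ and centre $c_Q$, let $w_Q$ be the probability density proportional to $(1+|x-c_Q|/R)^{-10d}$. Let $\|\cdot\|_{s,Q}$ be the norm of $L^s(w_Q)$. We use two standard facts. Both follow on multiplying by translates of a Schwartz function with spectrum in $B(0,c/R)$.

**(L1)** Suppose that $\|\sum f_\tau\|_s^s\leq\sum a_\tau\|f_\tau\|_s^s$ for all $f_\tau$ with spectra in $U_\tau+B(0,c/R)$. Then the same inequality holds for $\|\cdot\|_{s,Q}$, up to a constant depending on $c$, when the spectra lie in $U_\tau$.

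**(L2)** If $K$ is normalized and the spectrum of $f$ lies within $A/R$ of $\partial K$, then $\sup_Q|f|^2\lesssim R^n\|f\|_{2,Q}^2$. This is Bernstein's inequality, since that neighbourhood has volume $O(1/R)$.

**Lemma 6.1.** *Let $K$ be normalized, and let $R\leq R'$ with $R'$ large in terms of $A$. Let $(y_\tau,f_\tau)$ be an $A$-system in $K_{R'}$ with $y_\tau\in\partial K$ and $a_n(M_{R'}(y_\tau))\geq1/R$. Then (2.2) holds for the norms $\|\cdot\|_{s,Q}$, for every cube $Q$ of side $R$.*

*Proof.* Take $y\in\partial K$, and put $M:=M_{R'}(y)$, $a:=a_n(M)$, and $H:=\ker\ell_y$. We first show that $M$ contains the ball of $H$ of radius $ca$. If $aR'\leq2d$, this follows from (N1).

Otherwise, let $W$ be a hyperplane whose ball of radius $a$ lies in $M$. By (N2), $|\ell_y(u)|\leq|u|/(2d)$ on $W$. So the map $\Pi u:=u-\ell_y(u)y$ sends this ball onto a set containing the ball of $H$ of radius $a/2$. Moreover, $\Pi M\subseteq2M$, because $y/R'\in M$. This proves the assertion.

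Now let $y'\in\partial K$ satisfy $|y'-y|\leq c'a$, with $c'$ small. Then $z:=y'/\ell_y(y')$ lies in $y+H$ and $|z-y|\lesssim c'a$. Hence $z\in y+\frac12M$. Since $z^\flat=y'$, (N3) gives $\delta_{R'}(y,y')\lesssim1$.

Suppose that $\xi\in B_{R'}(y_\tau,A+1)$ and $\xi'\in B_{R'}(y_{\tau'},A+1)$ are within $4c''/R$ of each other. Then $|\xi^\flat-\xi'^\flat|\lesssim c''/R$. By (N3) and (M1), $a_n(M_{R'}(\xi^\flat))\gtrsim1/R$. If $c''$ is small in terms of $A$, the preceding paragraph and (N3) give $\delta_{R'}(y_\tau,y_{\tau'})\lesssim1$.

Therefore the sets $B_{R'}(y_\tau,A+1)+B(0,2c''/R)$ have bounded overlap. Apply Lemma 2.4 to the sets $B_{R'}(y_\tau,A)+B(0,c''/R)$, and then use (L1). ∎

We shall use Guth's multilinear Kakeya inequality [G] in the following form. Let $\mathbb T_1,\dots,\mathbb T_d$ be finite families of tubes of radius $R$ in $\mathbb R^d$. Suppose that the unit directions of any $d$ tubes, one from each family, have determinant at least $\vartheta$ in absolute value. Then, for $c_T\geq0$,
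$$\int\prod_{j=1}^d\Big(\sum_{T\in\mathbb T_j}c_T\mathbf 1_T\Big)^{1/n}\lesssim\vartheta^{-1/n}R^d\prod_{j=1}^d\Big(\sum_{T\in\mathbb T_j}c_T\Big)^{1/n}.$$
The next lemma is the ball inflation of [BD2]. We give the proof to make clear that no curvature is involved.

**Lemma 6.2.** *Let $R\leq R'$ be powers of two, and let $s\geq1$. For $\tau\in\mathcal T^j$, $j=1,\dots,d$, let $f_\tau$ have spectrum in a slab of thickness $A/R'$ with unit normal $\nu_\tau$. Assume that $|\det(\nu_{\tau_1},\dots,\nu_{\tau_d})|\geq\vartheta$ whenever $\tau_j\in\mathcal T^j$. Then, for every dyadic cube $Q'$ of side $R'$,*
$$\operatorname*{avg}_{Q\subseteq Q'}\prod_j\Big(\sum_{\tau\in\mathcal T^j}\|f_\tau\|_{s,Q}^s\Big)^{1/n}\lesssim\vartheta^{-1/n}\prod_j\Big(\sum_{\tau\in\mathcal T^j}\|f_\tau\|_{s,Q'}^s\Big)^{1/n},$$
*where $Q$ runs through the dyadic cubes of side $R$.*

*Proof.* Centre $Q'$ at the origin. Let $W_\tau$ be the convolution of $|f_\tau|^s$ with the weight of side $R$ centred at the origin. Then $W_\tau\approx\|f_\tau\|_{s,Q}^s$ on $Q$.

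Put $\varphi(t):=R'^{-1}(1+|t|/R')^{-10d}$. The condition on the spectrum gives $|f_\tau(x)|^s\lesssim\int|f_\tau(x+t\nu_\tau)|^s\varphi(t)\,dt$. Hence, for $x\in Q'$ with projection $x'$ on $\nu_\tau^\perp$,
$$W_\tau(x)\lesssim\int W_\tau(x'+t\nu_\tau)\varphi(t)\,dt.$$
The right-hand side is constant up to bounded factors on balls of radius $R$. Its integral over $|x'|\lesssim R'$ is $\lesssim R'^n\|f_\tau\|_{s,Q'}^s$.

So $W_\tau\leq\sum c_T\mathbf 1_T$ on $Q'$, for tubes $T$ of radius $R$ and direction $\nu_\tau$ with $\sum c_T\lesssim(R'/R)^n\|f_\tau\|_{s,Q'}^s$. Apply Guth's inequality and divide by $R'^d$. ∎

*Proof of Proposition 3.1.* We use induction on $d$. By Lemma 3.2, we may assume that $(p,\gamma)$ is admissible in dimension $d-1$ for every $\gamma>1$.

Let $\gamma_0$ be the infimum of the $\gamma$ for which $(p,\gamma)$ is admissible in dimension $d$. A standard system satisfies $\sum|M_K(x_k)|\lesssim|K|$, so Hölder's inequality gives $\gamma_0\leq p-1$. Suppose that $\gamma_0>1$, and put
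$$\eta:=\frac{\gamma_0-1}{4d},\qquad\gamma:=\gamma_0-\eta\geq1+7\eta.$$
We shall reach a contradiction by showing that $(p,\gamma)$ is admissible.

Let $\mathcal D<\infty$ be the best constant in (2.1), with exponent $\gamma$ and with $|K|$ in place of $\mathrm{vol}$, for standard systems with at most $J$ elements. Take such a system in a normalized body $K$, and put
$$X:=\sum_k|M_K(x_k)|^{-\gamma}\|f_k\|_p^p.$$
We shall fix integers $i_0<I$ depending only on $d$ and $\eta$, and then a large power of two $R_0$. Implicit constants may depend on $\eta$ and $I$, but not on $R_0$ or $J$. Constants $C$ in exponents of $R_0$ depend only on $d$.

**Step I: the scales.** The indices that are not $R_0^{2^I}$-close contribute at most $C_{R_0}X$. For each other index, put $y_k:=x_k^\flat$ and define $R_0\leq R_1\leq\dots\leq R_I$ as follows. The number $R_{i+1}$ is the largest power of two $R\in[R_i,R_i^2]$ such that
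$$a_n(M_R(y_k))\geq1/R_i.$$
By (N1), the value $R=R_i$ qualifies. Also by (N1), either $R_{i+1}=R_i^2$ or $a_n(M_{R_{i+1}}(y_k))<2/R_i$.

Let $v_i$ be the power of two with $v_i\leq|M_{R_i}(y_k)|<2v_i$. Then $R_i^{-d}\lesssim v_i\lesssim R_i^{-1}$. Call $(R_i,v_i)_{i\leq I}$ the *type* of $k$. There are $(\log R_0)^{O_I(1)}$ types.

Let $f$ be the sum of the $f_k$ of one type. It suffices to prove that
$$\|f\|_p^p\lesssim R_0^{-\eta}\mathcal DX.\tag{6.1}$$
Indeed, (6.1) gives $\mathcal D\leq C_{R_0}+\frac12\mathcal D$ for large $R_0$, so that $\mathcal D$ is bounded independently of $J$.

For each $i$, partition $\partial K$ into the Voronoi cells of a maximal $1$-separated set for $\delta_{R_i}$. Let $\mathcal T_i$ be the partition of the indices of our type according to the cells that contain $y_k$ at the levels $0,\dots,i$. For $\tau\in\mathcal T_i$, let $y_\tau$ be one of the $y_k$, $k\in\tau$.

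Since $\delta_{R_l}\leq\delta_{R_i}$ for $l\leq i$, a $\delta_{R_i}$-ball of radius $1$ contains $O(1)$ of the $y_\tau$. By Remark 2.3(c), $(y_\tau,f_\tau)_{\tau\in\mathcal T_i}$ is therefore an $O(1)$-system in $K_{R_i}$. Put $N_i:=\#\mathcal T_i$. Lemma 2.1, applied to $K_{R_{i+1}}$, gives in both of the above alternatives
$$N_{i+1}\lesssim R_{i+1}^{n/2},\qquad N_{i+1}\lesssim R_i^{-2}v_{i+1}^{-1}.\tag{6.2}$$
Similarly, $N_0\lesssim R_0^{n/2}$.

If $\mathcal T$ is a family of disjoint sets of indices, each contained in an element of $\mathcal T_i$, then Remark 2.3(a) and (c) give
$$\sum_{\tau\in\mathcal T}\|f_\tau\|_p^p\lesssim v_i^\gamma\mathcal DX.\tag{6.3}$$
We also note that
$$v_i^{\gamma-1}\lesssim R_i^{-7\eta}.\tag{6.4}$$

**Step II: slow growth.** Suppose that $R_{i+1}\leq R_i^{1+\eta}$ for some $i<I$. Apply Lemma 2.4 to $\mathcal T_{i+1}$, with $\beta_\tau=1$. By (6.2),
$$N_{i+1}^{p-2}=N_{i+1}\,N_{i+1}^{4/n}\lesssim v_{i+1}^{-1}(R_{i+1}/R_i)^2\leq v_{i+1}^{-1}R_{i+1}^{2\eta}.$$
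So (6.1) follows from (6.3) and (6.4). From now on we may assume that
$$R_i\geq R_0^{(1+\eta)^i}\qquad\text{for all }i\leq I.\tag{6.5}$$

**Step III: narrow cubes.** Let $\nu_k$ be the unit vector in the direction of $\ell_{y_k}$. Partition the unit sphere into $O(R_0^{dn})$ sets of diameter at most $R_0^{-d}$. Subdivide each $\tau\in\mathcal T_0$ according to the set containing $\nu_k$. This produces $Z\leq R_0^C$ *pieces* $\omega$.

Given a dyadic cube $Q$ of side $R_0$, call $\omega$ *significant* if $\|f_\omega\|_{L^p(Q)}\geq\|f\|_{L^p(Q)}/(2Z)$. Call $Q$ *narrow* if there is a unit vector $\mathbf e$ such that every significant piece contains some $k$ with $|\nu_k\cdot\mathbf e|\leq1/R_0$. Otherwise call $Q$ *broad*.

Let $Q$ be narrow, and let $\mathcal S$ be the set of the $\tau\in\mathcal T_0$ that contain a significant piece. Then $\|f\|_{L^p(Q)}\leq2\|\sum_{\tau\in\mathcal S}f_\tau\|_{L^p(Q)}$.

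Let $\pi$ be the orthogonal projection onto $\mathbf e^\perp$. For $\tau\in\mathcal S$, choose $k\in\tau$ with $|\nu_k\cdot\mathbf e|\leq1/R_0$. By (N2), $y_\tau$ is within $O(1/R_0)$ of the supporting hyperplane of $K_{R_0}$ with normal $\nu_k$, hence also of the one with normal $\pi\nu_k$. So $\pi y_\tau$ is within $O(1/R_0)$ of the boundary of $\pi K_{R_0}$.

Choose a maximal $1$-separated subset $(z_\sigma)$ of these points in $\pi K_{R_0}$, and divide $\mathcal S$ into classes $\sigma$ according to the nearest $z_\sigma$. Then $u_\sigma:=|M_{\pi K_{R_0}}(z_\sigma)|\lesssim1/R_0$. By (M1) and (M2), the class $\sigma$ has $\mathrm{vol}\lesssim u_\sigma$ in $K_{R_0}$.

Let $(y_\tau,h_\tau)_{\tau\in\mathcal S}$ be any $O(1)$-system in $K_{R_0}$. Freeze the variable along $\mathbf e$ and use the admissibility of $(p,1+\eta)$ in dimension $d-1$. Then use the admissibility of $(p,\gamma_0+\eta)$ in dimension $d$ within each class. We obtain
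$$\Big\|\sum_{\tau\in\mathcal S}h_\tau\Big\|_p^p\lesssim\sum_\sigma u_\sigma^{-1-\eta}\sum_{\tau\in\sigma}\Big(\frac{u_\sigma}{v_0}\Big)^{\gamma_0+\eta}\|h_\tau\|_p^p\lesssim R_0^{-4d\eta}v_0^{-\gamma_0-\eta}\sum_{\tau\in\mathcal S}\|h_\tau\|_p^p.$$
By (N1), adding $B(0,c/R_0)$ to the spectra of the $f_\tau$ still gives such a system. So (L1) yields
$$\|f\|_{L^p(Q)}^p\lesssim R_0^{-4d\eta}v_0^{-\gamma_0-\eta}|Q|\sum_{\tau\in\mathcal T_0}\|f_\tau\|_{p,Q}^p.$$
The right-hand side no longer involves $\mathbf e$. Sum over the narrow cubes and use (6.3). Since $v_0^{-2\eta}\lesssim R_0^{2d\eta}$, their total contribution is $\lesssim R_0^{-2d\eta}\mathcal DX$, in agreement with (6.1).

**Step IV: broad cubes.** If $Q$ is broad, we can choose successively significant pieces $\omega_1,\dots,\omega_d$, each containing a normal at distance more than $1/R_0$ from the span of the normals already chosen. The normals within one piece differ by at most $R_0^{-d}$. Hence
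$$|\det(\nu_{k_1},\dots,\nu_{k_d})|\geq R_0^{-n}/2\qquad\text{for all }k_j\in\omega_j.\tag{6.6}$$

Fix one of the at most $Z^d$ tuples satisfying (6.6), with all $f_{\omega_j}\neq0$. Let $Q_i(x)$ be the dyadic cube of side $R_i$ containing $x$, and put
$$G(x):=\prod_{j=1}^d\sup_{Q_0(x)}|f_{\omega_j}|^{2/d}.$$
On a broad cube $Q$ that gives rise to this tuple, $\|f\|_{L^p(Q)}^p\leq(2Z)^p\int_QG^{p/2}$. It therefore remains to estimate $R_0^C\int G^{p/2}$.

Let $\mathcal T_i^j$ consist of the non-empty intersections of $\omega_j$ with the elements of $\mathcal T_i$. For $i<I$ and $s\geq2$, put
$$\mathcal E_{i,s}(x):=\prod_{j=1}^d\Big(\sum_{\tau\in\mathcal T_{i+1}^j}\|f_\tau\|_{s,Q_i(x)}^s\Big)^{1/d}.$$
By the choice of the scales, Lemma 6.1 applies to any subfamily of $\mathcal T_{i+1}^j$ on cubes of side $R_i$. By (N2) and (6.6), Lemma 6.2 applies to the families $\mathcal T_{i+1}^j$ with $R=R_i$, $R'=R_{i+1}$, and $\vartheta^{-1/n}\approx R_0$.

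Fix $i\leq I-2$, and write $N:=N_{i+1}$. Put
$$s:=\frac{3n+2}{d},\qquad q:=\frac{3n+6}{d}.$$
We first prove that, on each dyadic cube $Q_i$ of side $R_i$,
$$\operatorname*{avg}_{Q_i}G^{3/2+1/n}\lesssim R_0^{C+i}\,N\,\mathcal E_{i,s}^{d/n}.\tag{6.7}$$
This is a multilinear restriction estimate, obtained from the Kakeya inequality as in [BCT].

For $\tau\in\mathcal T_l^j$ with $l\leq i+1$, let $\beta_\tau$ be the number of elements of $\mathcal T_{i+1}^j$ contained in $\tau$. For $0\leq l\leq i$, put
$$U_l(x):=\prod_j\Big(\sum_{\tau\in\mathcal T_{l+1}^j}\beta_\tau^{2-s}\|f_\tau\|_{s,Q_l(x)}^s\Big)^{1/d},$$
so that $U_i=\mathcal E_{i,s}$. By (L2) and Lemma 6.1, $G^{s/2}\lesssim R_0^CN^{s-2}U_0$. For $l<i$, Lemma 6.2 followed by Lemma 6.1 gives
$$\operatorname*{avg}_{Q_{l+1}}U_l^{d/n}\lesssim R_0\,U_{l+1}^{d/n}.$$
Iterating proves (6.7), because $sd/(2n)=3/2+1/n$ and $(s-2)d/n=1$.

Next, $\mathcal T_{i+1}^j$ has at most $N$ elements, so $(\mathcal E_{i,t}/N)^{1/t}$ is non-decreasing in $t$ by Hölder's inequality. Since $sd+4=qd$, it follows that
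$$\mathcal E_{i,s}^{d/n}\,\mathcal E_{i,2}^{2/n}\leq N^{2/n}\,\mathcal E_{i,q}^{d/n}.\tag{6.8}$$

Finally, apply Lemma 6.2 with exponent $q$. Then apply Hölder's inequality, using $q=\frac1d\cdot2+\frac nd\cdot p$, and Lemma 6.1 with exponent $2$ on $Q_{i+1}$. The result is
$$\operatorname*{avg}_{Q_{i+1}}\mathcal E_{i,q}^{d/n}\lesssim R_0\,\mathcal E_{i+1,2}^{1/n}\sum_j\sum_{\tau\in\mathcal T_{i+1}^j}\|f_\tau\|_{p,Q_{i+1}}^p.\tag{6.9}$$

The function $\mathcal E_{l,2}$ is positive and constant on dyadic cubes of side $R_l$. Combine (6.7)–(6.9), sum over the cubes $Q_{i+1}$, and use (6.3):
$$\int G^{3/2+1/n}\,\mathcal E_{i,2}^{2/n}\,\mathcal E_{i+1,2}^{-1/n}\lesssim R_0^{C+i}N^{1+2/n}v_{i+1}^\gamma\mathcal DX.$$
By (6.2), $N^{1+2/n}\lesssim R_{i+1}R_i^{-2}v_{i+1}^{-1}$. Put $b_i:=R_i^n\mathcal E_{i,2}/G$. Since $p/2=3/2+2/n$, the last estimate and (6.4) give
$$\int G^{p/2}\Big(\frac{b_i^2}{b_{i+1}}\Big)^{1/n}\lesssim R_0^{C+i}R_{i+1}^{-7\eta}\mathcal DX\qquad(i\leq I-2).\tag{6.10}$$

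We need one more estimate, at the last scale. By Hölder's inequality, $\mathcal E_{I-1,2}^{p/2}\leq N_I^{p/2-1}\mathcal E_{I-1,p}$. By (6.2), $N_I^{p/2-1}\leq N_I^{1+2/n}\lesssim v_I^{-1}$. So (6.3) and (6.4) give
$$\int\mathcal E_{I-1,2}^{p/2}\lesssim R_I^{-7\eta}\mathcal DX.\tag{6.11}$$

**Step V: conclusion.** By (6.5), we may choose $i_0$, depending only on $d$ and $\eta$, so that $R_0^{C+i}\leq R_{i+1}^\eta$ for $i\geq i_0$. Here $C$ is large enough to include the factor $Z^d(2Z)^p$ from Step IV. Put $I:=i_0+\lceil1/\eta\rceil+2$.

We claim that, at every point,
$$G^{p/2}\leq\mathcal E_{I-1,2}^{p/2}+\sum_{i=i_0}^{I-2}R_{i+1}^\eta\,G^{p/2}\Big(\frac{b_i^2}{b_{i+1}}\Big)^{1/n}.\tag{6.12}$$
This is clear unless $b_{i+1}>b_i^2R_{i+1}^{n\eta}$ for all $i_0\leq i\leq I-2$. In that case, put $t_i:=\log b_i/\log R_i$. Then
$$t_{i+1}>n\eta+\theta_it_i,\qquad\theta_i:=\frac{2\log R_i}{\log R_{i+1}}\in[1,2].$$
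By (L2) and Lemma 6.1, $b_i\gtrsim1$. So $t_{i_0}\geq-n\eta/4$ when $R_0$ is large, and therefore $t_{i_0+1}>0$. From that point on, $t_i$ increases by at least $n\eta$ at each step, whence $t_{I-1}\geq n$. This says that $G\leq\mathcal E_{I-1,2}$, and proves (6.12).

Integrate (6.12) and use (6.10) and (6.11). The broad cubes contribute $\lesssim R_0^{-\eta}\mathcal DX$, so (6.1) holds. Hence $(p,\gamma)$ is admissible although $\gamma<\gamma_0$. This contradiction shows that $\gamma_0\leq1$. ∎

## References

[BB] D. Békollé, A. Bonami, *Estimates for the Bergman and Szegő projections in two symmetric domains of $\mathbb C^n$*, Colloq. Math. 68 (1995).

[BBGR] D. Békollé, A. Bonami, G. Garrigós, F. Ricci, *Littlewood–Paley decompositions related to symmetric cones and Bergman projections in tube domains*, Proc. London Math. Soc. 89 (2004).

[BBGRS] D. Békollé, A. Bonami, G. Garrigós, F. Ricci, B. Sehba, *Analytic Besov spaces and Hardy-type inequalities in tube domains over symmetric cones*, arXiv:0902.2928.

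[BBPR] D. Békollé, A. Bonami, M. M. Peloso, F. Ricci, *Boundedness of weighted Bergman projections on tube domains over light cones*, Math. Z. 237 (2001).

[BCT] J. Bennett, A. Carbery, T. Tao, *On the multilinear restriction and Kakeya conjectures*, Acta Math. 196 (2006).

[BD1] J. Bourgain, C. Demeter, *The proof of the $\ell^2$ decoupling conjecture*, Ann. of Math. 182 (2015).

[BD2] J. Bourgain, C. Demeter, *A study guide for the $\ell^2$ decoupling theorem*, Chinese Ann. Math. Ser. B 38 (2017).

[BG] J. Bourgain, L. Guth, *Bounds on oscillatory integral operators based on multilinear estimates*, Geom. Funct. Anal. 21 (2011).

[BGN] D. Békollé, J. Gonessa, C. Nana, *Lebesgue mixed norm estimates for Bergman projectors: from tube domains over homogeneous cones to homogeneous Siegel domains of type II*, arXiv:1703.07854.

[BL] I. Bárány, D. G. Larman, *Convex bodies, economic cap coverings, random polytopes*, Mathematika 35 (1988).

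[BN] A. Bonami, C. Nana, *Some questions related to the Bergman projection in symmetric domains*, Adv. Pure Appl. Math. 6 (2015).

[BP1] K. Bampouras, K.-M. Perfekt, *Besov spaces and Schatten class Hankel operators for Hardy and Paley–Wiener spaces in higher dimensions*, arXiv:2409.04184.

[BP2] K. Bampouras, K.-M. Perfekt, *Boundary-weighted Fourier inequalities for convex domains*, arXiv:2608.19806.

[CP] M. Calzi, M. M. Peloso, *Boundedness of Bergman projectors on homogeneous Siegel domains*, arXiv:2204.00463.

[G] L. Guth, *The endpoint case of the Bennett–Carbery–Tao multilinear Kakeya conjecture*, Acta Math. 205 (2010).

[H] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer, 1983.

[K] H. Knothe, *Contributions to the theory of convex bodies*, Michigan Math. J. 4 (1957).

[N] C. Nana, *$L^{p,q}$-boundedness of Bergman projections in homogeneous Siegel domains of type II*, J. Fourier Anal. Appl. 19 (2013).

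[NT] C. Nana, B. Trojan, *$L^p$-boundedness of Bergman projections in tube domains over homogeneous cones*, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 10 (2011).

[PS] M. Pramanik, A. Seeger, *$L^p$ regularity of averages over curves and bounds for associated maximal operators*, Amer. J. Math. 129 (2007).

[R] H. Roy, *Uniform decoupling for convex curves*, arXiv:2505.02981.
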